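\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{babel}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Heis}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dir}{\operatorname{dir}}
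\newcommand{\lk}{\operatorname{Lk}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{Supp}}

\title{Compact Oka manifolds with contractible universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q56, 32Q30, 32Q55, 20F55}
\keywords{Oka manifold, aspherical manifold, universal cover, reflection group}

\begin{document}

\begin{abstract}
Let $K$ be a finite connected simplicial complex. We construct a compact Oka manifold that retracts onto $K$ and is aspherical whenever $K$ is. As a consequence we determine which groups are retracts of the fundamental group of a compact aspherical Oka manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question.

\begin{question} \label{questionmain}
Let $X$ be a compact Oka manifold that is aspherical, i.e. whose universal cover is contractible. Is the fundamental group $\pi_1(X)$ almost solvable? If not, which groups are retracts of such a fundamental group?
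\end{question}

Here a complex manifold $X$ is called Oka if, for every $k$ and every compact convex set $L \subset \C^k$, every holomorphic map from a neighbourhood of $L$ to $X$ is a uniform limit on $L$ of holomorphic maps $\C^k \rightarrow X$ \cite{For17}. Manifolds covered by $\C^n$ are the first examples.

We arrive at Question \ref{questionmain} by combining two classical problems. Iitaka's conjecture predicted that a compact K\"ahler manifold covered by $\C^n$ is finitely covered by a torus. Without the K\"ahler condition one meets nilmanifolds and solvmanifolds \cite{Nak75}, so, as in Auslander's conjecture on affine manifolds, the best conclusion one can hope for is that $\pi_1(X)$ is almost solvable. The compact quotients of $\mathrm{SL}_2(\C)$ are Oka, but they do not contradict this hope since they are not aspherical. In the opposite direction, Gromov \cite[0.7.B$''$]{Gro89} asked whether every finite complex has the homotopy type of an Oka manifold. Guo, Kusakabe and Wang recently obtained the following result on these two problems.

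\begin{theorem} \cite[Thm.1.1, Thm.1.5]{GKW26}
Every countable finite-dimensional CW complex is homotopy equivalent to an Oka open subset of some $\C^N$. The fundamental group of a compact K\"ahler Oka manifold is almost abelian.
\end{theorem}

The second assertion relies on the solution of Campana's abelianity conjecture in the preprint \cite{OAI26}. Thus open Oka manifolds have arbitrary topology, while compact K\"ahler ones are severely restricted. We show that compactness and asphericity alone impose no restriction of this kind.

\begin{theorem} \label{theoremmain}
Let $K$ be a finite connected simplicial complex. Then there exists a compact connected Oka manifold $X$ that retracts onto a subspace homeomorphic to $K$, and that is aspherical if $K$ is aspherical.

Moreover $X=\Gamma \backslash \Omega$, where $\Omega \subset \C^N$ is a semialgebraic Oka domain and $\Gamma$ is a polycyclic group of complex affine transformations acting freely and properly discontinuously on $\Omega$.
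\end{theorem}

Because of Poincar\'e duality one cannot ask for a homotopy equivalence between $X$ and $K$. The theorem settles both parts of Question \ref{questionmain}:

\begin{corollary} \label{corollarygroups}
A group is a retract of the fundamental group of a compact aspherical Oka manifold if and only if its classifying space is dominated by a finite complex.

In particular every torsion-free hyperbolic group is such a retract, and there are compact aspherical Oka manifolds whose fundamental group is not residually finite, or has unsolvable word problem.
\end{corollary}

The usual sources of compact complex manifolds with complicated topology do not help here: the twistor spaces of Taubes \cite{Tau92} are $S^2$-bundles, and the manifolds of Bosio and Meersseman \cite{BM06} have abelian fundamental group. We start instead from a real domain $U \subset \R^m$ on which a group of diagonal matrices acts with compact quotient. Such domains go back to the affine manifolds of Sullivan--Thurston and Benoist \cite{ST83, Ben94}, and we show that the reflection trick of Davis \cite{Dav83} can be carried out among them.

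The tube $\R^m+iU$ is not Oka in general; think of $U=\R_{>0}$. The main point is that it becomes Oka, for \emph{every} open set $U$, once each coordinate $\im w$ is replaced by the function
$$
\varphi(u,v,w)=\im w-\re(u \bar v)
$$
on $\C^3$. Indeed $\varphi$ stays bounded along the orbits of the flow $(e^s u, e^{-s} v, w)$, so we can apply the local criterion of An, Du, Guo, Wang and Xie (Theorem \ref{theoremcriterion}). A different family of Oka domains fibred over an arbitrary open set was obtained from this criterion in \cite[Sec.2.2]{GKW26}. The advantage of $\varphi$ is that a Heisenberg group acts simply transitively on its level sets. We can therefore form a compact quotient with the help of a cubic unit, as for the manifolds of Inoue and Oeljeklaus--Toma \cite{Ino74, OT05}.

If we do not insist on asphericity, the same construction prescribes the integral homotopy type in any finite range of degrees, up to a solvmanifold factor.

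\begin{theorem} \label{theoremhomotopy}
Let $K$ be a finite connected simplicial complex and let $d \geq 1$. Then there exist a compact connected Oka manifold $X$, a compact aspherical solvmanifold $M$ and a retraction $X \rightarrow M \times K$ that induces isomorphisms on $\pi_i$ for all $i \leq d$. In particular $\pi_i(X) \simeq \pi_i(K)$ for $2 \leq i \leq d$.
\end{theorem}

\section{Notation and basic constructions}

Contractible spaces are non-empty by convention. The support of a vector $\eta \in \R^I$ is the set $\supp \eta=\{a \in I \ | \ \eta_a \neq 0\}$.

We denote by $\theta>1$ the real root of the polynomial $T^3-T-1$ and by $\theta'$ one of its two non-real roots, and we set $\lambda:=\theta^2$. For a finite set $I$ the additive group $\R^I$ acts on the space $\R^I$ by
$$
h \cdot z := (\lambda^{h_a} z_a)_{a \in I}.
$$

The only result from Oka theory that we need is the following criterion, which is quoted in this form in \cite[Thm.2.2]{GKW26}.

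\begin{theorem} \label{theoremcriterion} \cite[Thm.1.3, Lemma 2.1]{ADGWX26}
Let $Y$ be a complex manifold. Suppose that every point of $Y$ has an open neighbourhood $V$ and finitely many holomorphic maps $f_j: V \times \C \rightarrow Y$ such that, for every $y \in V$, we have $f_j(y,0)=y$ and the vectors $\partial_s f_j(y,s)|_{s=0}$ span $T_yY$. Then $Y$ is Oka.
\end{theorem}

Since we may shrink $V$, it suffices to check the spanning condition at the given point.

\subsection{Tubes around a quadric}

Consider on $\C^2$ the indefinite Hermitian form
$$
\langle (u,v),(u',v') \rangle := u \bar v' + v \bar u',
$$
and on $\C^3=\C^2 \times \C$ the function
$$
\varphi(\zeta,w) := \im w - \tfrac12 \langle \zeta,\zeta \rangle = \im w - \re(u \bar v), \qquad \zeta=(u,v).
$$
In the standard real basis of $\C^2=\R^4$ the alternating form $\omega:=\im \langle \cdot,\cdot \rangle$ has integer coefficients. For every commutative ring $A$ we thus have a Heisenberg group $\Heis(A):=A^4 \times A$ with product
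$$
(\xi,c)(\xi',c') = (\xi+\xi', \ c+c'+\omega(\xi,\xi')).
$$
Every unit $e \in A$ defines an automorphism $(\xi,c) \mapsto (e\xi,e^2c)$ of $\Heis(A)$.

The map $(\zeta,w) \mapsto ((\zeta,\re w),\varphi(\zeta,w))$ is a diffeomorphism $\C^3 \rightarrow \Heis(\R) \times \R$. Under this diffeomorphism, left multiplication by $(\xi,c) \in \Heis(\R)$ becomes the complex affine map
\begin{equation} \label{equationaction}
(\zeta,w) \longmapsto \bigl(\zeta+\xi, \ w+c+i\langle \zeta,\xi \rangle+\tfrac{i}{2}\langle \xi,\xi \rangle \bigr).
\end{equation}
Indeed this map preserves $\varphi$, and it adds $c-\im \langle \zeta,\xi \rangle=c+\omega(\xi,\zeta)$ to $\re w$.

In order to obtain a lattice that is preserved by a dilation, we add a Galois conjugate copy of the group, as in the Borel--Smale examples of Anosov diffeomorphisms \cite{Sma67}. The ring $\sO:=\Z[\theta]$ embeds as a lattice in $\R \times \C$ by $\theta \mapsto (\theta,\theta')$. Hence $\Heis(\sO)$ is a cocompact lattice in
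$$
G:=\Heis(\R \times \C)=\Heis(\R) \times \Heis(\C).
$$
Fix a logarithm of $\theta'$. For $h \in \R$ let $\delta^h$ be the automorphism of $G$ defined by the unit $(\theta^h,\exp(h \log \theta'))$ of $\R \times \C$. Since $\theta(\theta^2-1)=1$, the element $\theta$ is a unit of $\sO$, so $\delta^h$ preserves $\Heis(\sO)$ for $h \in \Z$. We now set
$$
B:=\C^3 \times \Heis(\C)=\C^8
$$
and view $\varphi$ as a function on $B$. By what precedes $B$ is diffeomorphic to $G \times \R$, the second projection being $\varphi$. The group $G \rtimes \R$ acts on $B$ by
\begin{equation} \label{equationsemidirect}
(g,h)(g',x):=(g \, \delta^h(g'), \ \lambda^h x).
\end{equation}
This action is complex affine: $G$ acts by \eqref{equationaction} on $\C^3$ and by left translations on $\Heis(\C)$, while $h$ acts by $(\zeta,w) \mapsto (\theta^h \zeta,\theta^{2h}w)$ on $\C^3$ and by a complex linear map on $\Heis(\C)$.

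For an open set $U \subset \R^m$ we define the tube
$$
\Omega_U:=\{(p_1,\ldots,p_m) \in B^m \ | \ (\varphi(p_1),\ldots,\varphi(p_m)) \in U\} \subset \C^{8m}.
$$

\begin{lemma} \label{lemmatube}
Let $U \subset \R^m$ be open and non-empty. Then $\Omega_U$ satisfies the hypothesis of Theorem \ref{theoremcriterion}.
\end{lemma}

\begin{proof}
Let $p \in \Omega_U$ and set $x_a:=\varphi(p_a)$. The group $G^m$ acts on $\Omega_U$ by biholomorphisms, so we may suppose that $p_a=((0,0,ix_a),0)$ for every $a$. Choose $\rho>0$ such that $\prod_a [x_a-\rho,x_a+\rho] \subset U$. Then $\Omega_U$ contains the product of the sets
$$
\{q \in \C^3 \ | \ |\varphi(q)-x_a|<\rho\} \times \C^5.
$$
We construct families that move one factor of this product and fix the others. On the factors $\C^5$ we use translations. It remains to treat the point $q_0=(0,0,ix)$ of the set $Y=\{|\varphi-x|<\rho\} \subset \C^3$.

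The open set
$$
E:=\{(u,v,w) \in \C^3 \ | \ |\im w-x|+|uv|<\rho\}
$$
is contained in $Y$, and it is invariant under the holomorphic flow
$$
\psi_s(u,v,w):=(e^s u,e^{-s}v,w), \qquad s \in \C.
$$
Let $\alpha,\beta \in \R$ satisfy $|\alpha\beta|<\rho$. For $\xi=(\alpha,i\beta)$ and $c=0$ the map \eqref{equationaction} is
$$
g(u,v,w)=(u+\alpha, \ v+i\beta, \ w+\beta u+i\alpha v).
$$
It preserves $Y$, and $g(q_0)=(\alpha,i\beta,ix)$ lies in $E$. Thus $g^{-1}(E)$ is a neighbourhood of $q_0$, and
$$
f: g^{-1}(E) \times \C \rightarrow Y, \qquad f(q,s):=g^{-1}(\psi_s(g(q)))
$$
is holomorphic with $f(q,0)=q$. Its initial velocity at $q_0$ is
$$
(dg)^{-1}(\alpha,-i\beta,0)=(\alpha,-i\beta,-2\alpha\beta).
$$
Take $0<\varepsilon<\sqrt{\rho}$. The three choices $(\alpha,\beta)=(\varepsilon,0),(0,\varepsilon),(\varepsilon,\varepsilon)$ give a basis of $\C^3$.
\end{proof}

\begin{definition}
Let $\fa \subset \R^m$ be a linear subspace defined over $\Q$, and let $U \subset \R^m$ be an $\fa$-invariant open set. A compact slice for $U$ is a compact subset $C \subset U$ such that the map
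$$
\fa \times C \rightarrow U, \qquad (h,z) \mapsto h \cdot z
$$
is a homeomorphism.
\end{definition}

\begin{proposition} \label{propositionquotient}
Suppose that $U$ has a non-empty connected compact slice $C$. Then $\Omega_U$ is an Oka domain, and there exists a polycyclic group $\Gamma$ of complex affine transformations that acts freely and properly discontinuously on $\Omega_U$, such that $X:=\Gamma \backslash \Omega_U$ is a compact Oka manifold. Moreover $X$ is homeomorphic to $M \times C$, where $M$ is a compact aspherical solvmanifold.
\end{proposition}

\begin{proof}
Let $h \in \fa$ act on $G^m$ by $(\delta^{h_1},\ldots,\delta^{h_m})$, and set
$$
R:=G^m \rtimes \fa, \qquad \Gamma:=\Heis(\sO)^m \rtimes (\fa \cap \Z^m).
$$
The Lie group $R$ is solvable and diffeomorphic to a Euclidean space. The group $\Gamma$ is polycyclic, and it is a cocompact lattice in $R$ because $\fa$ is defined over $\Q$. Hence $M:=\Gamma \backslash R$ is a compact aspherical solvmanifold.

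By \eqref{equationsemidirect} the group $R$ acts on $\Omega_U \simeq G^m \times U$ by complex affine maps. Since $C$ is a slice, the $R$-equivariant map
$$
R \times C \rightarrow G^m \times U, \qquad ((g,h),z) \mapsto (g,h)(1,z)=(g,h \cdot z)
$$
is a homeomorphism. Thus $\Omega_U$ is connected, the action of $\Gamma$ is free and properly discontinuous, and $X$ is homeomorphic to $M \times C$.

The projection $\Omega_U \rightarrow X$ is a surjective local biholomorphism, so the families of Lemma \ref{lemmatube} induce families with the same properties on $X$. By Theorem \ref{theoremcriterion} both $\Omega_U$ and $X$ are Oka.
\end{proof}

\subsection{Complete cube complexes}

Let $I$ be a finite set. For a face $\sigma$ of the cube $[-1,1]^I$ we denote by $\dir \sigma \subset I$ the set of coordinates that are not constant on $\sigma$. For $\dir \sigma \subset J \subset I$ we denote by $\sigma^J$ the unique face that contains $\sigma$ and satisfies $\dir \sigma^J=J$. A subcomplex $C \subset [-1,1]^I$ is a non-empty union of faces, and the link of a vertex $y \in C$ is
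$$
\lk(y,C):=\{J \subset I \ | \ y^J \subset C\}.
$$
It contains the empty set and is closed under taking subsets.

\begin{definition} \label{definitioncomplete}
Let $(v_a)_{a \in I}$ be vectors in $\Z^n$, and let $\pi: \R^I \rightarrow \R^n$ be the map $\eta \mapsto \sum \eta_a v_a$. A subcomplex $C \subset [-1,1]^I$ is complete with respect to $(v_a)$ if, for every vertex $y \in C$ and every $x \in \R^n$, there exists a unique $\eta \in \R_{\geq 0}^I$ such that $\pi(\eta)=x$ and $\supp \eta \in \lk(y,C)$.
\end{definition}

In other words every link defines a complete simplicial fan. The fan may depend on the vertex, as for the hyperbolic $\R^n$-actions studied in \cite{ZM14}. For a single fan, the next lemma is the real form of the quotient construction of moment-angle manifolds \cite{PU12}.

\begin{lemma} \label{lemmaslice}
Let $C \subset [-1,1]^I$ be complete, and set $\fa:=\ker \pi$ and
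$$
U:=\{z \in \R^I \ | \ \sgn(z) \in C\},
$$
where $\sgn(z) \in \{-1,0,1\}^I$ is the vector of signs. Then $U$ is open, semialgebraic and $\fa$-invariant, and $C$ is a compact slice for $U$.
\end{lemma}

\begin{proof}
The set $U$ is defined by sign conditions, so it is semialgebraic and $\fa$-invariant. The point $\sgn(z)$ is the centre of a face of the cube, and $z \in U$ if and only if this face is contained in $C$. For $z'$ close to $z$ the point $\sgn(z')$ lies in this face, so $U$ is open.

For $y \in \{\pm 1\}^I$ let $O_y$ be the closed orthant containing $y$. If $y \notin C$, then $O_y$ meets neither $U$ nor $C$. If $y \in C$ and $L:=\lk(y,C)$, then
\begin{align*}
U \cap O_y &= \bigl\{z \in O_y \ | \ \{a \ | \ z_a=0\} \in L \bigr\}, \\
C \cap O_y &= \bigl\{z \in O_y \cap [-1,1]^I \ | \ \{a \ | \ |z_a|<1\} \in L \bigr\}.
\end{align*}
In particular $C \subset U$. The orthants are closed, $\fa$-invariant and finite in number. Hence it suffices to show that $\fa \times (C \cap O_y) \rightarrow U \cap O_y$ is bijective and proper.

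Given $z \in U \cap O_y$ and a large real number $N$, we set $J:=\{a \ | \ z_a=0\} \in L$ and define $\xi \in \R^I$ by
$$
\xi_a:=-\log_\lambda |z_a| \ \mbox{ if } a \notin J, \qquad \xi_a:=N \ \mbox{ if } a \in J.
$$

{\em Surjectivity.} Write $\pi(\xi)=\pi(\eta)$ with $\eta \geq 0$ and $\supp \eta \in L$. We claim that $J \subset \supp \eta$ for large $N$. By the uniqueness in Definition \ref{definitioncomplete}, the vector $\sum_{a \in J} v_a$ lies in none of the finitely many closed cones $\pi(\R_{\geq 0}^{J'})$ with $J' \in L$ and $J \not\subset J'$. Since $\pi(\xi)/N$ converges to this vector, the claim follows. Now $h:=\xi-\eta$ belongs to $\fa$, and $|(h \cdot z)_a|$ equals $\lambda^{-\eta_a}$ for $a \notin J$ and $0$ for $a \in J$. These numbers are at most $1$, with strict inequality exactly on $\supp \eta$. Thus $h \cdot z \in C$.

{\em Injectivity.} Suppose that $z$ and $h \cdot z$ both lie in $C \cap O_y$, with $h \in \fa$. For large $N$ the vectors $\xi$ and $\xi-h$ are non-negative, and their supports are $\{a \ | \ |z_a|<1\}$ and $\{a \ | \ |(h \cdot z)_a|<1\}$. Both supports belong to $L$ and $\pi(\xi)=\pi(\xi-h)$, so $h=0$.

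{\em Properness.} Otherwise there are sequences $z_k \rightarrow z$ in $C \cap O_y$ and $h_k \in \fa$ such that $\|h_k\| \rightarrow \infty$ and $h_k \cdot z_k \rightarrow z' \in U \cap O_y$. We may suppose that $h_k/\|h_k\|$ converges to a unit vector $h \in \fa$. If $h_a>0$ then $z_a=0$, and if $h_a<0$ then $z'_a=0$. Thus the positive and negative parts $h^+$ and $h^-$ of $h$ have their supports in $L$. Since $\pi(h^+)=\pi(h^-)$ we obtain $h^+=h^-$, so $h=0$, a contradiction.
\end{proof}

\begin{remark}
This already answers the first part of Question \ref{questionmain}. Let $(v_a)_{a \in \Z/5}$ generate, in cyclic order, the rays of a complete rational fan in $\R^2$. Let $C \subset [-1,1]^5$ be the union of the faces $\sigma$ with $\dir \sigma=\{a,a+1\}$ for some $a$. Then $C$ is complete, and it is a closed connected surface of Euler characteristic $32-80+40=-8$. We obtain a compact aspherical Oka manifold of dimension $40$ whose fundamental group has a hyperbolic surface group as a direct factor.
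\end{remark}

\subsection{Reflection groups}

We use the reflection trick of Davis in the following form. We recall his argument, since the statement is usually given for manifolds.

\begin{lemma} \label{lemmadavis} \cite{Dav83}, \cite[Sec.11.1]{Dav08}
Let $P$ be a finite connected aspherical CW complex, let $(D_\tau)_{\tau \in \sF}$ be a finite family of contractible subcomplexes, and let $c: \sF \rightarrow \sS$ be a map to a finite set. Suppose that
\begin{enumerate}[(i)]
\item if $D_{\tau_1},\ldots,D_{\tau_k}$ meet pairwise, then $D_{\tau_1} \cap \ldots \cap D_{\tau_k}$ is contractible;
\item if $\tau \neq \tau'$ and $c(\tau)=c(\tau')$, then $D_\tau \cap D_{\tau'}=\emptyset$.
\end{enumerate}
Let $\hat P$ be the quotient of $\{\pm 1\}^{\sS} \times P$ in which $(\epsilon,p)$ and $(\epsilon',p)$ are identified when $\epsilon$ and $\epsilon'$ differ only in coordinates $c(\tau)$ with $p \in D_\tau$. Then the connected components of $\hat P$ are aspherical.
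\end{lemma}

\begin{proof}
The universal cover $\tilde P$ is contractible. The preimage of $D_\tau$ in $\tilde P$ is a disjoint union of copies of $D_\tau$, which we call mirrors of colour $c(\tau)$. Consider a non-empty set of mirrors that meet pairwise. They lie over distinct $D_\tau$, and the union of these $D_\tau$ is contractible by (i) and the nerve theorem. The union of the mirrors is connected, so it is one sheet over this contractible set. Thus it is contractible.

Let $W$ be the right-angled Coxeter group with one generator for each mirror, two generators commuting if and only if the mirrors meet. For $p \in \tilde P$ let $W_p$ be the subgroup generated by the mirrors through $p$. Let $\sU$ be the quotient of $W \times \tilde P$ in which $(w,p)$ and $(w',p)$ are identified if $w^{-1}w' \in W_p$.

Sending a mirror of colour $S$ to the sign change in the coordinate $S$ defines a homomorphism $\chi: W \rightarrow \{\pm 1\}^{\sS}$, which is injective on every $W_p$ by (ii). Hence the group $\ker \chi \rtimes \pi_1(P)$ acts freely and cellularly on $\sU$. The quotient is the image of $\chi(W) \times P$ in $\hat P$, which is a connected component. All the components are homeomorphic, so it remains to see that $\sU$ is contractible.

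Let $\sU_l$ be the union of the chambers $\{w\} \times \tilde P$ such that $w$ has length at most $l$. Fix $w$ of length $l \geq 1$. By the standard properties of the length function \cite[Ch.4]{Dav08}, the generators $s$ such that $ws$ is shorter than $w$ form a non-empty finite set and commute pairwise. The union $D(w)$ of their mirrors is therefore contractible. If $p \in D(w)$, then $(w,p)$ lies in $\sU_{l-1}$. If $p \notin D(w)$, then $w$ is the unique shortest element of $wW_p$, so $(w,p)$ lies in no other chamber of $\sU_l$. Thus $\sU_l$ is obtained from $\sU_{l-1}$ by attaching contractible complexes along contractible subcomplexes. By induction every $\sU_l$ is contractible, and so is $\sU$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{theoremmain}]
By Lemma \ref{lemmaslice} and Proposition \ref{propositionquotient} it suffices to find a connected complete cube complex that retracts onto $K$ and is aspherical if $K$ is. Let $1,\ldots,n$ be the vertices of $K$.

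{\em 1st step. Embedding $K$ in a cubical torus.}
Set $I_0:=\{\pm 1,\ldots,\pm n\}$, and let $\sS$ be the set of non-empty subsets of $I_0$ that contain no pair $\{j,-j\}$. Grouping the coordinates $j$ and $-j$, we obtain a subcomplex
$$
\T:=\bigl(\partial [-1,1]^2 \bigr)^n \subset [-1,1]^{I_0}.
$$
Its faces are the faces $\sigma$ of the cube with $\dir \sigma \in \sS \cup \{\emptyset\}$. We identify the interval $[0,2]$ with the union of two adjacent edges of the square, the points $0,1,2$ being vertices. This makes $[0,2]^n$ a subcomplex of $\T$. By radial projection $K$ is homeomorphic to
$$
\{x \in [0,2]^n \ | \ \max\nolimits_j x_j=2, \ \supp x \mbox{ is a simplex of } K\}.
$$
This set is a subcomplex of $\T$, and from now on we call it $K$. We claim that
\begin{equation} \label{equationstar}
\mbox{for every face $\tau$ of $\T$, the set $\tau \cap K$ is empty or contractible.}
\end{equation}
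Indeed if $\tau \cap [0,2]^n$ is not empty, it is a product of sets of the form $\{0\}$, $\{1\}$, $\{2\}$, $[0,1]$ and $[1,2]$. Let $b$ be the point obtained by replacing each factor $[0,1]$ by $0$ and each factor $[1,2]$ by $2$. Along the segment from a point $x \in \tau \cap K$ to $b$, the coordinates of $x$ that are equal to $0$ or $2$ do not change. So the segment stays in $\tau \cap K$, and this set is star-shaped.

{\em 2nd step. The complex $C$.}
We call a pair $(\sigma,Z)$ admissible if $\sigma$ is a face of $K$, the set $Z \subset \sS$ is totally ordered by inclusion (and possibly empty), and
$$
\dir \sigma \subset S \quad \mbox{and} \quad \sigma^S \not\subset K \qquad \mbox{for all } S \in Z.
$$
If $(\sigma,Z)$ is admissible, so is $(\sigma',Z')$ for every face $\sigma' \subset \sigma$ and every $Z' \subset Z$. Set $I:=I_0 \sqcup \sS$ and
$$
C:=\bigcup_{(\sigma,Z) \ \mathrm{admissible}} \sigma \times \bigl\{t \in [-1,1]^{\sS} \ | \ |t_S|=1 \mbox{ for all } S \notin Z \bigr\} \ \subset \ [-1,1]^I.
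$$
With $\mathbf 1=(1,\ldots,1)$, the map $(y,t) \mapsto (y,\mathbf 1)$ retracts $C$ onto $K \times \{\mathbf 1\}$.

{\em 3rd step. The complex $C$ is complete.}
Let $e_1,\ldots,e_n$ be the standard basis of $\Z^n$. We use the vectors
$$
v_{\pm j}:=\pm e_j \quad (1 \leq j \leq n), \qquad v_S:=\sum_{i \in S} v_i \quad (S \in \sS).
$$
Fix a vertex $(y,\epsilon)$ of $C$ and set $L:=\lk(y,K)$. The link of $(y,\epsilon)$ in $C$ consists of the sets $T \sqcup Z$, where $T \in L$ and $Z$ is a totally ordered subset of $\sS \setminus L$ all of whose members contain $T$. By a representation of $x \in \R^n$ we mean a vector $\eta \geq 0$ with $\pi(\eta)=x$ whose support has this form.

Every $x \in \R^n$ can be written uniquely as
$$
x=\sum_{i \in T(x)} c_i v_i, \qquad T(x) \in \sS \cup \{\emptyset\}, \quad c_i>0.
$$
Let $\eta$ be a representation of $x$ with support $T \sqcup Z$. If $Z$ is empty, then $T(x)=T \in L$ and $\eta=c$. If $Z$ is not empty, let $S$ be its largest member. Expanding all the terms of $\pi(\eta)$ in the vectors $(v_i)_{i \in S}$ shows that $T(x)=S \notin L$. Moreover the union of $T$ and the other members of $Z$ is a proper subset of $S$: it is either the second largest member of $Z$, or the set $T$, which lies in $L$. Therefore $\eta_S=\min_{i \in S} c_i$. In both cases $\supp \eta$ involves only elements and subsets of $T(x)$.

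We show by induction on $|T(x)|$ that $x$ has exactly one representation. If $T(x) \in L$, then $c$ is the only one. Otherwise set $S:=T(x)$, $\mu:=\min_{i \in S} c_i$ and $x':=x-\mu v_S$, so that $T(x') \subsetneq S$. Every representation of $x$ contains the term $\mu v_S$, and deleting it gives a representation of $x'$. Conversely a representation of $x'$ involves only elements and subsets of $T(x')$, so adding the term $\mu v_S$ gives a representation of $x$. The induction hypothesis applies to $x'$, and this proves that $C$ is complete.

Completeness is a condition on the links. Hence the connected component $C^0$ of $C$ that contains $K \times \{\mathbf 1\}$ is also complete, and it retracts onto $K$.

{\em 4th step. If $K$ is aspherical, so is $C^0$.}
Set
$$
P:=\{(y,t) \in C \ | \ t_S \geq 0 \mbox{ for all } S \in \sS\}.
$$
Increasing a coordinate $t_S$ within $[0,1]$ does not lead out of $P$. Thus $P$ deformation retracts onto $K \times \{\mathbf 1\}$, so it is connected and aspherical. Let $\sF$ be the set of faces of $\T$ that meet $K$ but are not contained in $K$. For $\tau \in \sF$ we set $c(\tau):=\dir \tau \in \sS$ and
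$$
D_\tau:=\{(y,t) \in P \ | \ y \in \tau, \ t_{c(\tau)}=0\}.
$$
Distinct faces with the same set of directions are disjoint, which gives condition (ii) of Lemma \ref{lemmadavis}.

Let $(y,t) \in P$ lie in the piece of $C$ defined by an admissible pair $(\sigma,Z)$. If $t_S=0$, then $S \in Z$, so $\sigma^S \in \sF$ and $(y,t) \in D_{\sigma^S}$. Hence the sets $D_\tau$ containing $(y,t)$ are exactly the $D_{\sigma^S}$ with $t_S=0$. This has two consequences. First, the map $(\epsilon,(y,t)) \mapsto (y,(\epsilon_S t_S)_S)$ identifies the space $\hat P$ of Lemma \ref{lemmadavis} with $C$. Second, if $D_\tau$ meets $D_{\tau'}$, then one of the faces $\tau,\tau'$ contains the other, because $Z$ is totally ordered.

It remains to prove that $D:=D_{\tau_1} \cap \ldots \cap D_{\tau_k}$ is contractible for every chain $\tau_1 \subset \ldots \subset \tau_k$ in $\sF$ with $k \geq 1$. Set $Z:=\{c(\tau_1),\ldots,c(\tau_k)\}$, and define $t^0$ by $t^0_S:=0$ for $S \in Z$ and $t^0_S:=1$ otherwise. For every face $\sigma$ of $\tau_1 \cap K$ we have $\sigma^{c(\tau_l)}=\tau_l \not\subset K$, so $(\sigma,Z)$ is admissible. Thus $D$ contains $(\tau_1 \cap K) \times \{t^0\}$. Increasing the coordinates $t_S$ with $S \notin Z$ to $1$, we see that $D$ deformation retracts onto this set. The latter is non-empty, hence contractible by \eqref{equationstar}. Lemma \ref{lemmadavis} now shows that $C^0$ is aspherical.
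\end{proof}

\begin{proof}[Proof of Corollary \ref{corollarygroups}]
Let $\Pi$ be a group with classifying space $B\Pi$. If $\Pi$ is a retract of $\pi_1(X)$ for a compact aspherical manifold $X$, then $B\Pi$ is a homotopy retract of $X$, so it is dominated by a finite complex. Conversely, if $B\Pi$ is dominated by a finite complex, then $B\Pi \times S^1$ is homotopy equivalent to a finite simplicial complex $K$ \cite{Mat65}. This complex is aspherical and $\Pi$ is a retract of $\pi_1(K)=\Pi \times \Z$, so Theorem \ref{theoremmain} applies.

A torsion-free hyperbolic group has a finite classifying space, obtained from its Rips complex. The Baumslag--Solitar group $\langle a,b \ | \ ab^2a^{-1}=b^3 \rangle$ has a finite classifying space and is not residually finite \cite{BS62}. There is also a finite aspherical $2$-complex whose fundamental group has unsolvable word problem \cite{CM99}. Both properties pass to every finitely generated group containing the given one.
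\end{proof}

For the last theorem we replace the reflections in the coordinates $t_S$ by rotation groups.

\begin{proof}[Proof of Theorem \ref{theoremhomotopy}]
Let $C \subset [-1,1]^{I_0 \sqcup \sS}$ be the complete complex constructed in the first three steps of the proof of Theorem \ref{theoremmain}, and let $\fa$ and $U$ be given by Lemma \ref{lemmaslice}. Set $r:=d+2$ and consider the proper map
$$
\nu: \R^{I_0} \times (\R^r)^{\sS} \rightarrow \R^{I_0} \times \R^{\sS}, \qquad (y,t) \mapsto (y,(\|t_S\|)_{S}).
$$
Repeating each coordinate $h_S$ exactly $r$ times, we embed $\fa$ as a subspace of $\R^{I_0} \times (\R^r)^{\sS}$ that is defined over $\Q$. The map $\nu$ is then $\fa$-equivariant. Set $U':=\nu^{-1}(U)$ and $C':=\nu^{-1}(C)$, and let $h: U \simeq \fa \times C \rightarrow \fa$ be the first projection. The map
$$
z \longmapsto \bigl(h(\nu(z)), \ (-h(\nu(z))) \cdot z \bigr)
$$
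is a continuous inverse of $\fa \times C' \rightarrow U'$. Thus $C'$ is a compact slice for $U'$.

Denoting by $D^r$ the closed unit ball, we have
$$
C'=\bigcup_{(\sigma,Z) \ \mathrm{admissible}} \sigma \times \prod_{S \in Z} D^r \times \prod_{S \notin Z} \partial D^r.
$$
Give $D^r$ the cell structure with a vertex $* \in \partial D^r$, one cell of dimension $r-1$ and one of dimension $r$. Then $C'$ is obtained from $K \times \{*\}^{\sS}$ by attaching cells of dimension at least $r-1=d+1$. Hence $C'$ is connected and $\pi_i(K) \rightarrow \pi_i(C')$ is surjective for $i \leq d$. The projection $C' \rightarrow K$ is a retraction, so it induces isomorphisms on $\pi_i$ for $i \leq d$. Proposition \ref{propositionquotient} provides a compact Oka manifold homeomorphic to $M \times C'$, which finishes the proof.
\end{proof}

\begin{remarks}
1. If $K$ has $n$ vertices, the manifold in Theorem \ref{theoremmain} has dimension $8(3^n+2n-1)$. We have not tried to lower this number. Since our manifolds are covered by domains in $\C^N$, they contain no rational curves.

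2. Their universal covers are not Stein. Otherwise let $\varrho_a$ be the radius of the largest disc in $\Omega_U$ with a given centre and parallel to the axis of $w_a$. This function depends only on the image of the centre in $U$, and $-\log \varrho_a$ would be plurisubharmonic or identically $-\infty$. It is bounded above on the entire curves of Lemma \ref{lemmatube}, so it would be constant on each of them, hence constant. This forces $\varrho_a=\infty$ for all $a$, i.e. $U=\R^m$, which is impossible since $\fa \neq 0$ acts freely on $U$. The simplest case $U=\R_{>0}$ gives a solvmanifold with a left-invariant complex structure and non-Stein universal cover; manifolds of this kind were found earlier by Kanda \cite{Kan26}.

3. In view of the preceding remark, our method leaves open the case where the universal cover is $\C^n$ itself. We do not know whether every group that acts holomorphically, freely, properly discontinuously and cocompactly on $\C^n$ is almost solvable. For affine actions this is a case of Auslander's conjecture.
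\end{remarks}

\end{document}
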